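\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Fibonacci and $q$-zeta values in progressions]{Fibonacci zeta values and $q$-zeta values\\ in arithmetic progressions}
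\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that every arithmetic progression of positive integers contains infinitely many $k$ for which the Fibonacci zeta value $\sum_{n\ge1}F_n^{-k}$ is irrational. We prove the same for two standard $q$-analogues of $\zeta(k)$ at every algebraic $q$ with $0<|q|<1$. In each odd residue class, we bound the dimension of the span of these values from below by a power of the weight. The results come from one theorem on the Taylor coefficients of linear combinations of $q$-logarithms along formal curves.
\end{abstract}

\maketitle

\section{Introduction}

The arithmetic nature of zeta values at odd integers is a long-standing problem, and so is its counterpart for $q$-series. For $0<|q|<1$ and $k\ge1$, put
\[
\zeta_q(k)\coloneqq\sum_{n\ge1}\frac{n^{k-1}q^n}{1-q^n},\qquad
\zeta_q^{\mathrm{SZ}}(k)\coloneqq\sum_{n\ge1}\Bigl(\frac{q^n}{1-q^n}\Bigr)^k,\qquad
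\zeta_F(k)\coloneqq\sum_{n\ge1}\frac1{F_n^k}.
\]
The first series is the $q$-zeta value for which Zudilin \cite{Zu02} posed irrationality and independence problems. The second is the $q$-zeta value of Schlesinger and Zudilin \cite{Sch,Zu03}. The third, in which $F_n$ is the $n$-th Fibonacci number, is the Fibonacci zeta value.

For even $k$, the number $\zeta_q(k)$ is transcendental at algebraic $q$ by Nesterenko's theorem \cite{Nes}, and $\zeta_F(k)$ is transcendental by \cite{DNNS}. Much less is known for odd $k$. Erd\H{o}s \cite{Erd} proved that $\zeta_q(1)$ is irrational when $1/q\ge2$ is an integer, and Andr\'e-Jeannin \cite{AJ} proved that $\zeta_F(1)$ is irrational. When $1/q$ is an integer, Krattenthaler, Rivoal and Zudilin \cite{KRZ} showed that the $\zeta_q(k)$ with odd $k\le s$ span a $\Q$-vector space of dimension $\gg\sqrt s$; see \cite{JM} for a refinement. This is a $q$-analogue of the theorem of Ball and Rivoal \cite{BR}, whose recent developments include \cite{FSZ,Fis,FLSZ}.

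In these works the even values are removed by a reflection symmetry, which detects only the parity of $k$. They therefore leave open whether, for instance, any of $\zeta_q(5),\zeta_q(9),\zeta_q(13),\dots$ is irrational. We have found no result in the literature that reaches a finer residue class for any of the three series. Here we answer the question for all residue classes.

\begin{thm}\label{thm:AP}
Let $q$ be an algebraic number with $0<|q|<1$, and let $g\ge1$ and $r$ be integers. For a sequence $Z$, put
\[
d_Z(s)\coloneqq\dim_\Q\operatorname{span}_\Q\{Z(k)\mid 1\le k\le s,\ k\equiv r\ (\mathrm{mod}\ g)\}.
\]
The following bounds hold for all large $s$, with implied constants independent of $s$.
\begin{enumerate}
\item If $Z=\zeta_q^{\mathrm{SZ}}$, then $d_Z(s)\gg s^{1/(2g)}$.
\item If $Z=\zeta_q$, $g$ is even and $r$ is odd, then $d_Z(s)\gg s^{1/(2\varphi(g))}$, where $\varphi$ is Euler's function.
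\item If $Z=\zeta_F$, $g$ is even and $r$ is odd, then $d_Z(s)\gg s^{1/(2g)}$.
\end{enumerate}
\end{thm}

A progression with difference $g$ and an odd term $r$ contains all large integers congruent to $r$ modulo $2g$. Progressions of even integers are covered by part (1) and the transcendence results above. Hence we obtain the following.

\begin{cor}
Let $q$ be as above, and let $Z$ be one of $\zeta_q^{\mathrm{SZ}}$, $\zeta_q$ and $\zeta_F$. Every infinite arithmetic progression of positive integers contains infinitely many $k$ such that $Z(k)$ is irrational.
\end{cor}

The generating series of each sequence is a linear combination of $q$-logarithms composed with power series in an auxiliary variable. Averaging over roots of unity isolates a residue class and preserves this shape. Our main result, Theorem~\ref{thm:main}, treats all nondegenerate combinations of this kind, and the power series in it need not be algebraic or even convergent.

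Several ingredients of the proof have precedents. We use Laurent's interpolation determinants \cite{Lau}. Removing unwanted zeta values by a weighted sum of related series is the elimination technique of \cite{FSZ}. The polynomial factor that keeps our denominators small plays the same role as the Pochhammer factor in \cite{Fis}. Deducing non-vanishing from the absence of rational solutions of a difference equation is also the strategy of \cite[Section 5]{FLSZ}, in one variable. Our zero estimate adapts the stabilizer argument of \cite{MW,Phi} to formal curves that need not be subgroups.

Section~\ref{sec:idea} sketches the method. Section~\ref{sec:formulation} states the main theorem and introduces the objects used in its proof. Section~\ref{sec:zero} contains the zero estimates, and Section~\ref{sec:proof} completes the proof. We deduce Theorem~\ref{thm:AP} in Section~\ref{sec:appl} and list some remaining problems in Section~\ref{sec:questions}. Two technical statements are proved in Appendix~\ref{app}.

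\subsection*{Notation}
We fix a number field $\K\subset\C$ and $q\in\K$ with $0<|q|<1$. Enlarging $\K$ does not affect our statements, so we assume $i\in\K$. We write $\cO_\K$ for its ring of integers and $q^\Z$ for the group generated by $q$. The order of a formal Laurent series in $v$ is denoted by $\ord$, with $\ord0=\infty$.

\section{The idea of the proof}\label{sec:idea}

This section is only a guide, and the proofs do not depend on it.

\subsection{The case of one variable}
The $q$-logarithm $L(y)=\sum_{m\ge1}q^my/(1-q^my)$ satisfies
\begin{equation}\label{eq:gen}
L(e^v)=\sum_{k\ge1}\zeta_q(k)\frac{v^{k-1}}{(k-1)!}.
\end{equation}
Suppose that $\zeta_q(1),\dots,\zeta_q(s)$ lie in $\K$. Since $L(qy)-L(y)$ is a rational function, the first $s$ coefficients of $L(q^\nu e^v)$ lie in $\K$ for all $0\le\nu\le A$.

Multiply $L$ by $\Pi(y)=\prod_{|m|\le K}(1-q^my)$, where $K$ is larger than $A$. This clears the denominators $1-q^m$ from those coefficients, and it removes the poles in $|y|\le|q|^{-K}$. Near the points $q^\nu$, the function $\Pi L$ then differs from its Taylor polynomial of degree $N$ by about $|q|^{NK}$. On the other hand, the algebraic numbers involved have logarithmic height $O(K^2+NA)$. For $K=\tau A$ and $N=\tau^2A$, the ratio of $NK$ to this height has order $\tau$.

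For large $\tau$, Liouville's inequality therefore produces polynomials $P,Q$ of degree $O(N)$, not both zero, such that $PL+Q$ vanishes to order $s$ at every $q^\nu$. If $s$ is much larger than $\tau^2$, then $-Q/P$ must satisfy the $q$-difference equation of $L$. That equation has no rational solution.

\subsection{The case of a progression}
If only the values with $k\equiv r\pmod g$ lie in $\K$, we use the sum $\sum_{\omega^g=1}\omega^{1-r}L(e^{\omega v})$. In general no translation of $v$ multiplies all its arguments by nontrivial powers of $q$. We therefore regard it as the restriction to a curve of a function on a torus of dimension $D$, and we translate the whole curve by $q^\nu$ with $\nu\in\Z^D$. The estimates do not change. There are now about $sA^D$ conditions and $N^D$ unknowns, so the contradiction appears when $s$ is much larger than $\tau^{2D}$.

\section{Formulation of the main theorem}\label{sec:formulation}

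\subsection{The $q$-logarithm}
Put $f(y)\coloneqq y/(1-y)$ and
\[
L(y)\coloneqq\sum_{m\ge1}f(q^my).
\]
This function is meromorphic on $\C$, with simple poles at $q^{-1},q^{-2},\dots$. For $j\in\Z$, the difference $\Gamma_j(y)\coloneqq L(q^jy)-L(y)$ is rational:
\begin{equation}\label{eq:Gamma}
\Gamma_j(y)=-\sum_{m=1}^{j}f(q^my),\qquad
\Gamma_{-j}(y)=\sum_{m=1-j}^{0}f(q^my)\qquad(j\ge0).
\end{equation}
It satisfies
\begin{equation}\label{eq:cocycle}
\Gamma_{j+j'}(y)=\Gamma_j(y)+\Gamma_{j'}(q^jy)\qquad(j,j'\in\Z).
\end{equation}

\subsection{Admissible families}

\begin{defn}
A family $(w_l,\phi_l)_{1\le l\le n}$ of pairs of elements of $\K[[v]]$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] For every $l$, we have $\phi_l(0)\notin\{0,q^{-1},q^{-2},\dots\}$ and $\phi_l'(0)\ne0$.
\item[(A2)] If $\phi_l^a/\phi_1^b$ is constant for some $l$ and some nonzero integers $a,b$, then $a=\pm b$.
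\item[(A3)] Let $J$ be the set of $l$ with $\phi_l\in q^\Z\phi_1\cup q^\Z\phi_1^{-1}$. Then $\sum_{l\in J}w_l\ne0$.
\end{enumerate}
The \emph{rank} of the family is the rank of the multiplicative group generated by the series $\phi_l/\phi_l(0)$.
\end{defn}

\begin{rem}\label{rem:A2}
Given (A1), condition (A2) holds whenever $|\phi_l'(0)/\phi_l(0)|$ is independent of $l$. This follows by taking logarithmic derivatives at $v=0$. Conditions (A2) and (A3) exclude degenerate combinations such as $L(q\phi)-L(\phi)$.
\end{rem}

\begin{thm}\label{thm:main}
Let $(w_l,\phi_l)_{1\le l\le n}$ be an admissible family of rank $D$, and write
\[
\Xi\coloneqq\sum_{l=1}^nw_l\,L(\phi_l)=\sum_{k\ge0}\xi_kv^k\in\C[[v]].
\]
There is a constant $c>0$ such that, for all large $s$,
\[
\dim_\Q\operatorname{span}_\Q\{\xi_0,\dots,\xi_{s-1}\}\ge c\,s^{1/(2D)}.
\]
\end{thm}

We fix an admissible family in Sections~\ref{sec:formulation}--\ref{sec:proof} and in the appendix. All constants may depend on $\K$, on $q$ and on this family.

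\subsection{Translates of the curve}
Put $\alpha_l\coloneqq\phi_l(0)$. The group generated by the $\phi_l/\alpha_l$ lies in $1+v\K[[v]]$, so it is free. Choose a basis $\psi_1,\dots,\psi_D$ and write
\[
\phi_l=\alpha_l\psi^{\mu_l},\qquad\mu_l\in\Z^D\setminus\{0\},
\]
in multi-index notation. Let $\be_1,\dots,\be_D$ be the standard basis of $\Z^D$, and let $a_l$ be the first coordinate of $\mu_l$. We choose the $\psi_i$ so that $\mu_1=a_1\be_1$ with $a_1>0$. By (A1), at least one $\psi_i'(0)$ is nonzero.

Let $x=(x_1,\dots,x_D)$ be variables, and put $y_l\coloneqq\alpha_lx^{\mu_l}$. Let $\sigma_i$ be the $\C$-automorphism of $\C(x)$ that multiplies $x_i$ by $q$ and fixes the other variables. For a Laurent polynomial $P$ and $\nu\in\Z^D$, define
\[
P[\nu]\coloneqq P(q^{\nu_1}\psi_1,\dots,q^{\nu_D}\psi_D)\in\C[[v]].
\]
Then $(\sigma_iP)[\nu]=P[\nu+\be_i]$ and $y_l[\nu]=q^{\nu\cdot\mu_l}\phi_l$. Since $\phi_l$ is not constant, this evaluation extends, with values in $\C((v))$, to fractions whose denominators are products of factors $1-q^my_l$.

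\begin{defn}
For $X\in\C[[v]]$ and $\nu\in\Z^D$, put
\[
\Psi^X_\nu\coloneqq X+\sum_{l=1}^nw_l\,\Gamma_{\nu\cdot\mu_l}(\phi_l)\in\C((v)).
\]
\end{defn}

For $X=\Xi$, this gives
\begin{equation}\label{eq:true}
\Psi^\Xi_\nu=\sum_{l=1}^nw_l\,L(y_l[\nu]).
\end{equation}
We allow arbitrary $X$ because we shall replace $\Xi$ by an approximation with algebraic coefficients.

\subsection{The difference equation}
Choose a basis $b_1,\dots,b_t$ of the $\K$-span of $w_1,\dots,w_n$. These series are also linearly independent over $\C$. Write $w_l=\sum_jc_{lj}b_j$, and put
\[
h_j\coloneqq\sum_{l=1}^nc_{lj}\,\Gamma_{a_l}(y_l)\in\K(x).
\]
By \eqref{eq:cocycle}, for every $X$ and $\nu$ we have
\begin{equation}\label{eq:diff}
\Psi^X_{\nu+\be_1}-\Psi^X_\nu=\sum_{j=1}^tb_j\,h_j[\nu].
\end{equation}

\begin{lem}\label{lem:res}
At least one $h_j$ is not of the form $G-\sigma_1G$ with $G\in\C(x)$.
\end{lem}

\begin{proof}
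Let $S$ be the set of $z\in\C^\times$ with $\alpha_1z^{a_1}\in q^\Z$. For $G\in\C(x)$, define the finite sum
\[
\res(G)\coloneqq\sum_{z\in S}\operatorname*{Res}_{x_1=z}G\,\frac{dx_1}{x_1}\in\C(x_2,\dots,x_D).
\]
Since $qS=S$, we have $\res(\sigma_1G)=\res(G)$.

If $\mu_l$ is not a multiple of $\be_1$, then $l\notin J$. In this case $y_l$ involves one of $x_2,\dots,x_D$, so $f(q^my_l)$ has no pole along any divisor $x_1=z$ with $z\in\C^\times$.

If $\mu_l=a_l\be_1$, then $a_l=\varepsilon a_1$ with $\varepsilon=\pm1$ by (A2). The form $f(q^my_l)\,dx_1/x_1$ has $a_1$ simple poles in $\C^\times$, each with residue $-1/a_l$. They all lie in $S$ if the constant $y_l/y_1^\varepsilon=\phi_l/\phi_1^\varepsilon$ belongs to $q^\Z$, that is, if $l\in J$. Otherwise none of them lies in $S$.

By \eqref{eq:Gamma}, it follows that $\res(\Gamma_{a_l}(y_l))$ equals $a_1$ for $l\in J$ and $0$ for $l\notin J$. Therefore
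\[
\sum_j\res(h_j)\,b_j=a_1\sum_{l\in J}w_l\ne0
\]
by (A3), and some $\res(h_j)$ is nonzero.
\end{proof}

\section{Zero estimates}\label{sec:zero}

Let $\cP(N)$ be the space of complex Laurent polynomials in $x$ with exponents in $[-N,N]^D$. For an integer $A\ge0$, put $\cB(A)\coloneqq\{0,1,\dots,A\}^D$.

\begin{prop}\label{prop:single}
There is a constant $c_1$ with the following property. Let $\lambda\ge1$, and let $A$ be large in terms of $\lambda$. Then every nonzero $\Delta\in\cP(\lambda A)$ satisfies
\[
\min_{\nu\in\cB(A)}\ord\Delta[\nu]\le c_1\lambda^D.
\]
\end{prop}

The proof is in Appendix~\ref{app:single}.

\begin{lem}\label{lem:weights}
There is a constant $c_2$ with the following property. Let $\lambda\ge1$, and let $A$ be large in terms of $\lambda$. If $\Delta_1,\dots,\Delta_t\in\cP(\lambda A)$ are not all zero, then
\[
\min_{\nu\in\cB(A)}\ord\sum_jb_j\Delta_j[\nu]\le c_2\lambda^D.
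\]
\end{lem}

\begin{proof}
We use induction on the number of nonzero $\Delta_j$. There are at most $t$ steps, so we may enlarge the constant at each one. Put $E_\nu\coloneqq\sum_jb_j\Delta_j[\nu]$, and assume after renumbering that $\Delta_1\ne0$.

Suppose that all ratios $\Delta_j/\Delta_1$ are constant. Then $E_\nu=b\,\Delta_1[\nu]$ for a nonzero $b$ in the $\C$-span of the $b_j$. The nonzero elements of this finite-dimensional space have bounded order, so Proposition~\ref{prop:single} gives the assertion.

Now suppose that some ratio is not constant. The points $q^\nu$ with $\nu\in\Z^D$ are Zariski dense, so this ratio is moved by some $\sigma_i$. Hence the Laurent polynomials
\[
\Delta_j'\coloneqq\Delta_j\,\sigma_i\Delta_1-\Delta_1\,\sigma_i\Delta_j\in\cP(3\lambda(A-1))
\]
are not all zero. Fewer of them are nonzero than before, because $\Delta_1'=0$ and $\Delta_j=0$ implies $\Delta_j'=0$. Moreover,
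\[
\sum_jb_j\Delta_j'[\nu]=(\sigma_i\Delta_1)[\nu]\,E_\nu-\Delta_1[\nu]\,E_{\nu+\be_i}.
\]
We conclude by the induction hypothesis, applied with $3\lambda$ and $A-1$.
\end{proof}

\begin{prop}\label{prop:zero}
There is a constant $c_3$ with the following property. Let $\lambda\ge1$, and let $A$ be large in terms of $\lambda$. For every $X\in\C[[v]]$ and all $P,Q_1,\dots,Q_t\in\cP(\lambda A)$, not all zero, we have
\[
\min_{\nu\in\cB(A)}\ord\Bigl(P[\nu]\Psi^X_\nu+\sum_jb_jQ_j[\nu]\Bigr)\le c_3\lambda^D.
\]
\end{prop}

\begin{proof}
If $P=0$, this is Lemma~\ref{lem:weights}. Assume $P\ne0$, and denote the series in parentheses by $E_\nu$. Fix a product $V$ of factors $1-q^my_l$ such that every $Vh_j$ is a Laurent polynomial, and put
\[
\Delta_j\coloneqq V\bigl(h_jP\,\sigma_1P+P\,\sigma_1Q_j-Q_j\,\sigma_1P\bigr).
\]
For large $A$, these lie in $\cP(3\lambda(A-1))$. The equation $\Delta_j=0$ means $h_j=Q_j/P-\sigma_1(Q_j/P)$, so they are not all zero by Lemma~\ref{lem:res}. By \eqref{eq:diff},
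\[
\sum_jb_j\Delta_j[\nu]=V[\nu]\bigl(P[\nu]\,E_{\nu+\be_1}-(\sigma_1P)[\nu]\,E_\nu\bigr).
\]
Lemma~\ref{lem:weights}, applied with $3\lambda$ and $A-1$, gives the assertion with $c_3=3^Dc_2$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Parameters}
Put $M\coloneqq\max_l\|\mu_l\|_1$ and $C_0\coloneqq M(3n+1)+1$. Let $s$ and $\tau$ be positive integers such that
\begin{equation}\label{eq:tau}
\tau\ge3M,\qquad c_3(C_0\tau^2)^D<s.
\end{equation}
Let $A$ be an integer that is large in terms of $s$ and $\tau$, and put
\[
K\coloneqq\tau A,\qquad N\coloneqq\tau^2A,\qquad H\coloneqq K^2=NA.
\]
\emph{In this section, the constants implied by $O(\cdot)$ are independent of $s$, $\tau$ and $A$.} We write $O_s(\cdot)$ when dependence on $s$ is allowed. Since $A$ is chosen last, any quantity that is $O_s(N^s)$ may be bounded by $\exp(H)$.

For $\nu\in\cB(A)$, we have
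\begin{equation}\label{eq:range}
|\nu\cdot\mu_l|\le MA\le K/3.
\end{equation}
Define
\[
\Pi(y)\coloneqq\prod_{m=-K}^K(1-q^my),\qquad
\gamma\coloneqq\prod_{l=1}^n\Pi(y_l)\in\cP(3MnN).
\]
The \emph{low coefficients} of a power series are those of $v^0,\dots,v^{s-1}$.

\subsection{Arithmetic and analytic estimates}

\begin{lem}\label{lem:arith}
Let $\nu\in\cB(A)$, $\|\mu\|_\infty\le C_0N$ and $1\le j\le t$. Then
\[
b_j\,x^\mu[\nu],\qquad(x^\mu\gamma)[\nu],\qquad(x^\mu\gamma)[\nu]\,\Psi^0_\nu
\]
belong to $\K[[v]]$, and all conjugates of their low coefficients have absolute value at most $\exp(O(H))$. There is a positive integer $\beta\le\exp(O(H))$, independent of $\nu,\mu,j$, that multiplies all these low coefficients into $\cO_\K$.
\end{lem}

\begin{proof}
By \eqref{eq:cocycle}, we have $\Gamma_{\nu\cdot\mu_l}(\phi_l)=-\Gamma_{-\nu\cdot\mu_l}(y_l)[\nu]$. By \eqref{eq:Gamma} and \eqref{eq:range}, this is a sum of at most $K$ terms $\pm f(q^my_l)[\nu]$ with $|m|\le K$. The denominator of each term is one of the $n(2K+1)$ binomial factors of $\gamma$. After expanding the remaining factors, each of the three series is a sum of $\exp(O(K))$ terms of the form
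\[
\pm\,q^{a}\,\alpha_1^{k_1}\cdots\alpha_n^{k_n}\,b\,\psi^{\mu'}.
\]
Here $|a|=O(K^2+NA)=O(H)$, $0\le k_l\le2K+1$, $\|\mu'\|_\infty=O(N)$, and $b$ is one of the fixed series $1,b_j,w_l$.

Modulo $v^s$, we have
\[
\psi^{\mu'}\equiv\sum_{j_1+\dots+j_D<s}\ \prod_{i=1}^D\binom{\mu_i'}{j_i}(\psi_i-1)^{j_i}.
\]
Thus the low coefficients of $b\psi^{\mu'}$ have a common denominator depending only on $s$, and their conjugates are $O_s(N^s)$. The powers of $q$ and of the $\alpha_l$ contribute a factor $\exp(O(H))$ to the common denominator and to the conjugates.
\end{proof}

\begin{lem}\label{lem:analytic}
There are $U_1,\dots,U_t\in\cP((C_0-1)N)$ such that, for all $\nu\in\cB(A)$ and $\|\mu\|_\infty\le N$, the low coefficients of
\[
(x^\mu\gamma)[\nu]\,\Psi^\Xi_\nu-\sum_jb_j\,(x^\mu U_j)[\nu]
\]
have absolute value at most $\exp(O(H))\,|q|^{\tau H/2}$.
\end{lem}

\begin{proof}
The function $\Pi L$ is holomorphic for $|y|<|q|^{-K-1}$. On the circle $|y|=|q|^{-K}$, the polynomials $\Pi(y)$ and $\Pi(y)f(q^my)$ with $1\le m\le K$ are bounded by
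\[
\prod_{|m|\le K}(1+|q|^{m-K})\le\exp(O(H)),
\]
and $\sum_{m>K}|f(q^my)|=O(1)$. By Cauchy's inequality,
\[
\Pi(y)L(y)=\sum_{k\ge0}\ell_ky^k,\qquad|\ell_k|\le\exp(O(H))\,|q|^{Kk}.
\]
Put $T(y)\coloneqq\sum_{k<N}\ell_ky^k$. By \eqref{eq:range}, for $k\ge1$ the low coefficients of $y_l[\nu]^k$ are $O_s(k^s|\alpha_l|^k|q|^{-Kk/3})$. For large $A$, they are at most $2^{-k}|q|^{-Kk/2}$ for every $k\ge1$. Hence the low coefficients of $(\Pi L-T)(y_l[\nu])$ are at most
\[
\exp(O(H))\,|q|^{KN/2}=\exp(O(H))\,|q|^{\tau H/2}.
\]

Define
\[
U_j\coloneqq\sum_lc_{lj}\,T(y_l)\prod_{l'\ne l}\Pi(y_{l'})\in\cP(MN+3MnN).
\]
By \eqref{eq:true}, the series in the statement equals
\[
\sum_lw_l\cdot(\Pi L-T)(y_l[\nu])\cdot\Bigl(x^\mu\prod_{l'\ne l}\Pi(y_{l'})\Bigr)[\nu].
\]
The low coefficients of the first and third factors are at most $\exp(O(H))$, as in the proof of Lemma~\ref{lem:arith}.
\end{proof}

Let $d$ be the dimension of the $\Q$-span of $\xi_0,\dots,\xi_{s-1}$. By the \emph{other embeddings} of $\K$ we mean its embeddings into $\C$ apart from the inclusion and its complex conjugate. We need the following form of Dirichlet's theorem, which is proved in Appendix~\ref{app:dirichlet}.

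\begin{lem}\label{lem:dirichlet}
For $0<\delta<1$, there are $u,p_0,\dots,p_{s-1}\in\cO_\K$ with $u\ne0$ such that
\[
|u|=O_s(\delta^{-d}),\qquad|u\xi_k-p_k|=O_s(\delta)\quad(0\le k<s),
\]
and the images of $u,p_0,\dots,p_{s-1}$ under the other embeddings are $O_s(1)$. The implied constants do not depend on $\delta$.
\end{lem}

\subsection{The determinant}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:dirichlet} with
\[
\delta\coloneqq|q|^{\tau H/(2d+2)},
\]
and put $X\coloneqq u^{-1}\sum_{k<s}p_kv^k$. To a family $(E_\nu)_{\nu\in\cB(A)}$ of power series we attach the column vector of all their low coefficients. Consider the matrix whose columns come from the families
\begin{align*}
\text{(I)}\quad&E_\nu=b_j\,x^\mu[\nu]&&(1\le j\le t,\ \|\mu\|_\infty\le C_0N),\\
\text{(II)}\quad&E_\nu=u\,(x^\mu\gamma)[\nu]\,\Psi^X_\nu&&(\|\mu\|_\infty\le N).
\end{align*}
There are $R\coloneqq(2N+1)^D$ columns of type (II), and the total number $R'$ of columns is $O(R)$.

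A nontrivial linear relation among the columns gives $P,Q_1,\dots,Q_t\in\cP(C_0N)$, not all zero, such that $P[\nu]\Psi^X_\nu+\sum_jb_jQ_j[\nu]$ has order at least $s$ for every $\nu\in\cB(A)$. This is impossible by \eqref{eq:tau} and Proposition~\ref{prop:zero} with $\lambda=C_0\tau^2$. So the matrix has a nonzero minor $\mathcal D$ of size $R'$.

Since $u\Psi^X_\nu=u\Psi^0_\nu+\sum_{k<s}p_kv^k$, Lemma~\ref{lem:arith} shows that $\beta^{R'}\mathcal D\in\cO_\K$. Under each of the other embeddings, all entries of the matrix are at most $\exp(O(H))$. We also have $R'!\le\exp(R'H)$ for large $A$. Hence the images of $\mathcal D$ under the other embeddings are at most $\exp(O(RH))$.

To estimate $\mathcal D$ itself, write
\[
u\Psi^X_\nu\equiv u\Psi^\Xi_\nu+\sum_{k<s}(p_k-u\xi_k)v^k\pmod{v^s}.
\]
From the column of type (II) with index $\mu$, subtract the column attached to $u\sum_jb_j(x^\mu U_j)[\nu]$. The latter is a $\C$-linear combination of columns of type (I), so $\mathcal D$ does not change. By Lemmas~\ref{lem:arith}--\ref{lem:dirichlet}, the entries of the new column are at most
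\[
\exp(O(H))\bigl(\delta^{-d}|q|^{\tau H/2}+\delta\bigr)\le\exp(O(H))\,\delta.
\]
It follows that $|\mathcal D|\le\exp(O(RH))\,\delta^R$.

The norm of the nonzero algebraic integer $\beta^{R'}\mathcal D$ has absolute value at least $1$. Therefore
\[
1\le\exp(O(RH))\,\delta^{2R}=\exp(O(RH))\,|q|^{\tau RH/(d+1)},
\]
which gives $\tau=O(d+1)$. For all large $s$, there is an integer $\tau\gg s^{1/(2D)}$ satisfying \eqref{eq:tau}. This proves the theorem.
\end{proof}

\section{Zeta values in a residue class}\label{sec:appl}

We now prove Theorem~\ref{thm:AP}. Below, $\omega$ runs through the $g$-th roots of unity, and $\K$ is chosen to contain all the algebraic numbers that occur.

\subsection{The Schlesinger--Zudilin values}
Put $z_m\coloneqq q^m/(1-q^m)$. Then $f((1+v)q^m)=(1+v)z_m/(1-vz_m)$, so
\[
\frac{v}{1+v}\,L(1+v)=\sum_{k\ge1}\zeta_q^{\mathrm{SZ}}(k)v^k.
\]
Take
\[
\phi_\omega\coloneqq1+\omega v,\qquad w_\omega\coloneqq\omega^{-r}\frac{\omega v}{1+\omega v},
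\]
with $\omega=1$ as the first index. Then $\Xi=g\sum_{k\equiv r}\zeta_q^{\mathrm{SZ}}(k)v^k$. Condition (A1) is clear, and (A2) follows from Remark~\ref{rem:A2}. We have $J=\{1\}$, so (A3) holds. The rank is at most $g$. Theorem~\ref{thm:main} gives part (1).

\subsection{The values $\zeta_q(k)$}
Let $g$ be even and $r$ odd. Take $\phi_\omega\coloneqq e^{\omega v}$ and $w_\omega\coloneqq\omega^{1-r}$, again with $\omega=1$ first. By \eqref{eq:gen},
\[
\Xi=g\sum_{k\equiv r}\zeta_q(k)\frac{v^{k-1}}{(k-1)!}.
\]
Conditions (A1) and (A2) hold as before. Here $J=\{1,-1\}$ and $w_1+w_{-1}=2$, so (A3) holds. The rank is that of the additive group generated by the $g$-th roots of unity, namely $\varphi(g)$. This gives part (2).

\subsection{The Fibonacci zeta values}
Let $g$ be even and $r$ odd. Put $\theta\coloneqq(1+\sqrt5)/2$ and $q\coloneqq\theta^{-2}$. For $\varepsilon=\pm1$, let $S_\varepsilon(z)$ be the power series square root of $z^2+4\varepsilon$ with $S_1(0)=2$ and $S_{-1}(0)=2i$. Put
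\[
\rho_\varepsilon^\pm(z)\coloneqq\frac{z\pm S_\varepsilon(z)}2.
\]
These series satisfy
\begin{equation}\label{eq:rho}
\rho_\varepsilon^+\rho_\varepsilon^-=-\varepsilon,\qquad
\rho_\varepsilon^\pm(-z)=-\rho_\varepsilon^\mp(z).
\end{equation}
For $y=\theta^{-m}$ and $\varepsilon=(-1)^m$, Binet's formula reads $\sqrt5F_m=y^{-1}-\varepsilon y$. Hence
\[
\frac{z}{\sqrt5F_m-z}=\frac{zy}{1-zy-\varepsilon y^2}
=\frac{z}{S_\varepsilon(z)}\bigl(f(\rho_\varepsilon^+y)-f(\rho_\varepsilon^-y)\bigr).
\]
We sum separately over even and odd $m\ge1$. With $z=\sqrt5\,v$, this gives
\begin{equation}\label{eq:fib}
\sum_{k\ge1}\zeta_F(k)v^k
=\frac{z}{S_1}\bigl(L(\rho_1^+)-L(\rho_1^-)\bigr)
+\frac{z}{S_{-1}}\bigl(L(\theta\rho_{-1}^+)-L(\theta\rho_{-1}^-)\bigr).
\end{equation}
Replace $v$ by $\omega v$, multiply by $\omega^{-r}$, and sum over $\omega$. We obtain a family of $4g$ pairs with $\Xi=g\sum_{k\equiv r}\zeta_F(k)v^k$. We take $\phi_1\coloneqq\rho_1^+(z)$.

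The four arguments of $L$ in \eqref{eq:fib} have constant terms $1,-1,i\theta,-i\theta$. Their logarithmic derivatives at $v=0$ all have absolute value $\sqrt5/2$. So (A1) and (A2) hold.

If $l\in J$, then $\phi_l(0)\in q^\Z$, and thus $\phi_l=\rho_1^+(\omega z)$ for some $\omega$. Comparing logarithmic derivatives gives $\omega=\pm1$. Both signs occur, because $\rho_1^+(-z)=1/\rho_1^+(z)$ by \eqref{eq:rho}. Therefore
\[
\sum_{l\in J}w_l=\bigl(1+(-1)^{r+1}\bigr)\frac{z}{S_1(z)}\ne0,
\]
and (A3) holds.

Finally, by \eqref{eq:rho}, the group generated by the $\phi_l/\phi_l(0)$ is generated by the series $\rho_\varepsilon^+(\omega z)/\rho_\varepsilon^+(0)$, where $\varepsilon=\pm1$ and $\omega$ is taken up to sign. So the rank is at most $g$. This gives part (3) and completes the proof of Theorem~\ref{thm:AP}.

\section{Remaining questions}\label{sec:questions}

\begin{itemize}
\item \textbf{The exponent.} We expect $d_Z(s)$ to grow linearly. For $g=2$, part (2) of Theorem~\ref{thm:AP} has the same order as the bound of \cite{KRZ}, but our exponents decrease as $g$ grows. Does Theorem~\ref{thm:main} hold with an exponent independent of $D$?
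\item \textbf{Individual values.} The theorem does not identify a particular irrational value in a progression. It would be useful to bound the least such $k$ by a polynomial in $g$.
\item \textbf{Sparser sets.} Averaging over roots of unity isolates only periodic sets of weights. Is $\zeta_F(k)$ irrational for infinitely many primes $k$?
\end{itemize}

\appendix

\section{Deferred proofs}\label{app}

\subsection{Proof of Proposition~\ref{prop:single}}\label{app:single}
Let $\T\coloneqq(\C^\times)^D$. A subvariety of $\T$ is always closed and irreducible, and its degree is the degree of its closure in $\mathbb P^D$. Let $Z$ be a subvariety, let $z\in Z$, and let $\fa\subset\cO_{\T,z}$ be an ideal that is primary for the maximal ideal. We write $\mult(\fa,Z)$ for the Hilbert--Samuel multiplicity of $\fa\cO_{Z,z}$.

We use two standard facts. Suppose that $\dim Z\ge1$, that $G$ is a polynomial of total degree at most $N$ that is not identically zero on $Z$, and that $\sum m_{Z'}Z'$ is the divisor of $G$ on $Z$.
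\begin{enumerate}
\item[(F1)] We have $\sum m_{Z'}\deg Z'\le N\deg Z$, by B\'ezout's theorem. By iteration, a subset of $\T$ defined by polynomials of degree at most $N$ has at most $N^j$ irreducible components of codimension $j$.
\item[(F2)] If $G\in\fa\cO_{Z,z}$, then $\mult(\fa,Z)\le\sum_{Z'\ni z}m_{Z'}\mult(\fa,Z')$; see \cite[Theorems 14.7 and 14.9]{Mat}.
\end{enumerate}

For $\mu\in\Z^D\setminus\{0\}$, the series $\log\psi^\mu$ is a nonzero element of the finite-dimensional space spanned by the $\log\psi_i$. Hence there is an integer $\kappa\ge1$ such that
\begin{equation}\label{eq:kappa}
\ord(\psi^\mu-1)\le\kappa\qquad(\mu\ne0).
\end{equation}

Let $\Delta\in\cP(\lambda A)$ be nonzero, and let $s\ge1$ be an integer such that $\ord\Delta[\nu]\ge s$ for all $\nu\in\cB(A)$. We must show that $s=O(\lambda^D)$. After multiplying by a monomial, we may assume that $\Delta$ is a polynomial of total degree at most $2D\lambda A$. In this subsection, put
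\[
B\coloneqq\Bigl\lfloor\frac{A}{D+1}\Bigr\rfloor,\qquad
N\coloneqq\lfloor2D\lambda A\rfloor+\kappa(B+1),\qquad
\Sigma\coloneqq\{q^\nu\mid\nu\in\cB(B)\}\subset\T.
\]
Then $N=O(\lambda(B+1))$.

For $z=q^\nu\in\Sigma$, let $\fa_z$ be the kernel of
\begin{equation}\label{eq:jet}
\cO_{\T,z}\longrightarrow\C[[v]]/(v^s),\qquad G\longmapsto G[\nu].
\end{equation}
Some $\psi_i'(0)$ is nonzero, so this map is surjective. In suitable local parameters $t_1,\dots,t_D$, we therefore have $\fa_z=(t_1^s,t_2,\dots,t_D)$, and so $\mult(\fa_z,\T)=s$. By assumption, the translates $\Delta(q^{\nu'}x)$ with $\nu'\in\cB(DB)$ lie in $\fa_z$ for every $z\in\Sigma$.

\begin{lem}\label{lem:coset}
Let $A$ be large in terms of $\lambda$. Let $Z$ be a subvariety of positive dimension on which all $\Delta(q^\nu x)$ with $\nu\in\cB(DB)$ vanish. Then some monomial $x^\mu$ with $\mu\ne0$ is constant on $Z$.
\end{lem}

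\begin{proof}
For $0\le k\le D$, let $W_k\subset\T$ be the common zero set of the $\Delta(q^\nu x)$ with $\nu\in\cB(kB)$. Let $d_k$ be the largest dimension of a subvariety of $W_k$ that contains $q^\nu Z$ for some $\nu\in\Z^D$. Then
\[
D-1\ge d_0\ge d_1\ge\dots\ge d_D\ge1,
\]
so $d_k=d_{k+1}$ for some $k<D$. Choose a subvariety $Y\subset W_{k+1}$ of this dimension containing such a translate of $Z$, and let $j$ be its codimension.

For $\nu\in\cB(B)$, the subvariety $q^\nu Y$ lies in $W_k$, contains a translate of $Z$ and has dimension $d_k$. So it is an irreducible component of $W_k$. By (F1), there are at most $N^j$ distinct subvarieties among these $q^\nu Y$.

Let $S\subset\T$ be the stabilizer of $Y$. The characters of $\T$ that are trivial on $S$ form a lattice $\Lambda\subset\Z^D$ of rank $D-\dim S$. If $q^\nu Y=q^{\nu'}Y$, then $\mu\cdot\nu=\mu\cdot\nu'$ for all $\mu\in\Lambda$, since $q$ is not a root of unity. A linear map of rank $h$ takes at least $(B+1)^h$ values on $\cB(B)$. Therefore
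\[
(B+1)^{D-\dim S}\le N^j.
\]
Since $N=O(\lambda(B+1))$, for large $A$ this forces $\dim S\ge D-j=\dim Y$. For $y\in Y$, we have $yS\subset Y$, so $Y=yS$. As $Y\ne\T$, the lattice $\Lambda$ is nonzero. Any nonzero $\mu\in\Lambda$ gives a monomial that is constant on $Y$, hence on a translate of $Z$, hence on $Z$.
\end{proof}

\begin{lem}\label{lem:cut}
Let $A$ be large in terms of $\lambda$, and let $Z$ be a subvariety of positive dimension. There is a polynomial $G$ of degree at most $N$, not identically zero on $Z$, such that $G\in\fa_z\cO_{Z,z}$ for all $z\in\Sigma\cap Z$.
\end{lem}

\begin{proof}
If some $\Delta(q^\nu x)$ with $\nu\in\cB(DB)$ is not identically zero on $Z$, we take it for $G$. Otherwise, by Lemma~\ref{lem:coset}, some $x^\mu$ with $\mu\ne0$ is constant on $Z$. Choose a coordinate $x_i$ that is not constant on $Z$, and put
\[
G\coloneqq\prod_{m=0}^B(x_i-q^m)^\kappa.
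\]
This polynomial has degree at most $N$ and is not identically zero on $Z$.

Let $z=q^\nu\in\Sigma\cap Z$. Then $\ord G[\nu]\ge\kappa$, while $\ord(x^\mu-z^\mu)[\nu]\le\kappa$ by \eqref{eq:kappa}. Since \eqref{eq:jet} is surjective, $G$ lies in $\fa_z+(x^\mu-z^\mu)$. The function $x^\mu-z^\mu$ vanishes on $Z$, so $G\in\fa_z\cO_{Z,z}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
We show by induction on $\dim Z$ that every subvariety $Z$ satisfies
\[
\sum_{z\in\Sigma\cap Z}\mult(\fa_z,Z)\le N^{\dim Z}\deg Z.
\]
If $Z$ is a point, the left-hand side is $0$ or $1$. Otherwise, take $G$ as in Lemma~\ref{lem:cut}, and let $\sum m_{Z'}Z'$ be its divisor on $Z$. By (F2), the induction hypothesis and (F1), the left-hand side is at most
\[
\sum_{Z'}m_{Z'}N^{\dim Z-1}\deg Z'\le N^{\dim Z}\deg Z.
\]
For $Z=\T$, we obtain $s(B+1)^D\le N^D$, and hence $s=O(\lambda^D)$.
\end{proof}

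\subsection{Proof of Lemma~\ref{lem:dirichlet}}\label{app:dirichlet}
Let $\eta_1,\dots,\eta_d$ be a $\Z$-basis of the group generated by $\xi_0,\dots,\xi_{s-1}$. We regard $\cO_\K^{d+1}$ as a lattice in $(\K\otimes_\Q\mathbb R)^{d+1}$, with coordinates $(u,r_1,\dots,r_d)$. At the complex place given by $\K\subset\C$, impose the conditions
\[
|u|\le C\delta^{-d},\qquad|u\eta_j-r_j|\le\delta\quad(1\le j\le d).
\]
At every other archimedean place, require all $d+1$ coordinates to have absolute value at most $1$. These conditions define a symmetric convex body whose volume is $C^2$ times a positive number independent of $\delta$.

By Minkowski's theorem, for some $C=O_s(1)$ this body contains a nonzero lattice point. If $u=0$ there, then each $r_j$ has norm of absolute value at most $\delta^2<1$, so the point is zero. Thus $u\ne0$. Write $\xi_k=\sum_jn_{kj}\eta_j$ with $n_{kj}\in\Z$. The numbers $p_k\coloneqq\sum_jn_{kj}r_j$ have the required properties.\qed

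\end{document}
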